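\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title[The monomial case in dimension 4]{A strategy for the monomial case in dimension 4, and local principalization on fourfolds in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kawanoue and Matsuki solved the monomial case of the local resolution game in ambient dimension 3. We treat ambient dimension 4, in every characteristic $p>0$ and for every multiplicity $p^e$, allowing smooth centers that leave the locus of maximal order. The strategy does not depend on a valuation. As a consequence, every ideal on a smooth fourfold is principalized by a finite tower of \'etale covers and blow ups with smooth centers.
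\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Acknowledgement}
The game, the monomial case and the invariant $\mathrm H$ are taken from Kawanoue--Matsuki \cite{KM1,KM2}, who follow Benito--Villamayor \cite{BV}. Cleaning and the use of polygons go back to Hironaka \cite{Hi}. Bounding a jump by differentiation is Moh's idea \cite{Moh}, and offsetting jumps by halving is familiar from Hauser \cite{Ha}. Newton polygons over a base in fewer variables come from Zariski \cite{Z}, and were used for vector fields in \cite{CRS}. The dichotomy of Section 5 is Kaplansky's \cite{Ka}, and the use of definability there is in the spirit of \cite{HL}.

\section{Introduction}

\subsection{The local version of the problem}
A \emph{position} is the henselian local ring $k\{u\}$ of a smooth variety at a closed point, together with a boundary, which is a union of coordinate hyperplanes. We blow up a smooth center having normal crossings with the boundary. An opponent, the ``devil'' of \cite{KM2}, then picks a closed point above the given one, and the exceptional divisor joins the boundary. We may also enlarge the boundary at will.

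Given a goal, a position is \emph{winning} if we can force the goal in finitely many moves, and \emph{losing} otherwise. Every move from a losing position has a losing outcome.

\subsection{Earlier work}
Theorem 1 of \cite{KM2} wins this game in the monomial case with $\tau=1$ in ambient dimension 3. Embedded resolution of surfaces is known in complete generality \cite{CJS}. Cossart and Piltant \cite{CP1,CP2} proved non-embedded resolution of threefolds. Their embedded input follows a valuation, and concerns purely inseparable or Galois equations of degree $p$. Cutkosky and Mourtada \cite{CM} reduce the multiplicity under a defectless projection, and record that embedded local uniformization in dimension 4 is not known. In higher dimensions the residual order can grow without bound \cite{HP}.

Resolution in large characteristic is the subject of the recent report \cite{PS}, and general approaches are proposed in the preprints \cite{Hu,T}. We use none of these three.

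\subsection{Results}
\begin{thm}\label{main}
Let $W$ be a smooth variety of dimension $4$, $E$ a simple normal crossing divisor, and $\mathcal I$ a nonzero ideal sheaf.
\begin{enumerate}
\item At every closed point we can force the total transform of $\mathcal I$ to be generated by a monomial in coordinates adapted to the boundary.
\item There is a finite tower $W\leftarrow W_1\leftarrow\dots\leftarrow W_l$ of \'etale surjections and blow ups, with smooth centers having normal crossings with the boundary, such that $\mathcal I\mathcal O_{W_l}$ is invertible and its support forms a normal crossing divisor with the boundary.
\end{enumerate}
\end{thm}

The main step is Theorem \ref{mon}, our counterpart in dimension 4 of \cite[Theorem 1]{KM2}. From the monomial case it reaches either the tight monomial case or $\mathrm{inv}_{\mathrm{MON},\heartsuit}<1$. In the latter situation toric blow ups lower the multiplicity. Section 8 says what remains unproved.

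\subsection{Strategy}
The proof has four steps.
\begin{enumerate}
\item Induction on the integer part $n$ of the residual order (Sections 2 and 3).
\item An algorithm that fibers the three coefficient variables over a surface. From a losing position it produces a nested sequence of discs (Section 4).
\item Control of the non-integer exponents of the fiber variable near the limit of these discs (Section 5).
\item A halving argument showing that the order eventually falls below $n$, in spite of jumps (Section 6).
\end{enumerate}
Section 7 deduces Theorem \ref{main}.

\subsection{Assumption on the base field}
The field $k$ is algebraically closed of characteristic $p>0$. In Sections 2--6 one may also read $k\{u\}$ as $k[[u]]$.

\section{Description of the setting}

\noindent\fbox{\textbf{Setting}}\quad Let $\mathcal O=k\{u_1,u_2,u_3\}$, with a boundary. We are given:
\begin{itemize}
\item[1.] a monic $h\in\mathcal O[z]$ of degree $d$ with $h(0,z)=z^d$;
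\item[2.] a boundary monomial $M$ with exponents in $\Q_{\ge0}$, such that $(\theta-\theta')/M$ is integral over $\mathcal O$ for all roots $\theta,\theta'$ of $h$.
\end{itemize}
Let $q$ be the largest power of $p$ dividing $d$. We play on $\mathcal O$, and $h,M$ are pulled back.

This includes the monomial case with $\tau=1$, with $d=p^e$ and $M=M_{\rm usual}$. Indeed, by \cite[4.1]{KM2} the $i$-th Hasse derivative of $h$ is divisible by $M^{d-i}$ for $0<i<d$, and Taylor expansion at $\theta$ gives condition 2.

\subsection{Invariant $\mathrm H$ and faces}
Call a monomial \emph{integer} if all its exponents are integers, and \emph{fractional} otherwise. \emph{Cleaning} deletes the integer monomials. A series in $u^{1/q}$ is uniquely $\sum u^\alpha\phi_\alpha$, with $\alpha\in[0,1)^3$ and integer series $\phi_\alpha$, its \emph{components}. An integer series that divides it modulo integer series divides every $\phi_\alpha$ with $\alpha\ne0$. The same holds for Laurent polynomials at a point of a torus.

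A weight $\lambda\in\mathbb R^3_{\ge0}$ defines a monomial valuation, which we extend to the roots of $h$. Put
\[
\mathrm H(\lambda)=\max_{r\in\mathcal O}\min\{\lambda(h(r))/d,\ \lambda(M)\}
=\max_{r\in\mathcal O}\min\{\lambda(\theta-r),\ \lambda(M)\}.
\]
The maximum exists because $\lambda(\mathcal O)$ is discrete. We call $\lambda$ \emph{capped} if $\mathrm H(\lambda)=\lambda(M)$.

If $\lambda(\theta-r)<\lambda(M)$, all the $\theta-r$ have the same initial form $g$. The initial form of $h(z+r)$ is then $(z^q-g^q)^{d/q}$, so $g$ has exponents in $\frac1q\Z$. The element $r$ is optimal exactly when $g$ has a fractional monomial. The cleaned $g$ is then independent of $r$, and we call it the \emph{face} $\Phi_\lambda$. If the same valuation is monomial in other coordinates, or in a later position, its face there is obtained by substituting and cleaning.

\begin{lem}\label{conc}
Every exponent $P$ of $\Phi_\lambda$ satisfies $\lambda'(P)\ge\mathrm H(\lambda')$ for all $\lambda'$. If equality holds and $\lambda'$ is not capped, then $P$ occurs in $\Phi_{\lambda'}$. Finitely many weights have a common optimal $r$.
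\end{lem}
\begin{proof}
Choose $r$ with $\mathrm{in}_\lambda(\theta-r)=\Phi_\lambda$, and $r'$ optimal for $\lambda'$. Let $\delta$ be the sum of the terms of $r-r'$ of $\lambda'$-value $<\mathrm H(\lambda')$. Then $r_1=r-\delta$ is optimal for $\lambda'$.

The form $g=\mathrm{in}_\lambda(\theta-r_1)$ has $g^d=\pm\mathrm{in}_\lambda h(r_1)$, so $\lambda'(g)\ge\mathrm H(\lambda')$. The terms of $\delta$ are integer and cannot cancel against $\Phi_\lambda$. Hence none contributes to $g$, and $g=\Phi_\lambda$. In the case of equality, $\mathrm{in}_\lambda$ and $\mathrm{in}_{\lambda'}$ commute on $h(r_1)$, which gives the second claim. The same argument shows that $r_1$ stays optimal for every weight for which $r$ was optimal.
\end{proof}

Thus $\mathrm H$ is concave, and has finitely many linear pieces by Dickson's lemma.

\subsection{The goal}
\begin{defn}
A chart $(x;v)$, with boundary variables $x$ and free variables $v$, is \emph{prepared} if $\mathrm H$ is linear on the weights supported on $x$. Either all these weights are capped, and we call the chart capped, or the interior ones have a common face $N\Phi(v)$ with $N$ a monomial in $x$. The \emph{order} of the chart is $\mathrm{ord}\,\Phi$.
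\end{defn}

Blow ups of coordinate strata can refine any rational fan \cite{DP}. We call them \emph{toric moves}. They allow us to force a prepared chart.

\begin{thm}\label{mon}
In the Setting, we can force a prepared chart that is capped or has order $<1$.
\end{thm}

In the language of \cite{KM2}, a capped chart is a tight monomial case of Type II, and order $<1$ implies $\mathrm{inv}_{\mathrm{MON},\heartsuit}<1$.

\section{Inductive scheme in terms of the order}

Assume that Theorem \ref{mon} fails. Let $n\ge1$ be the least integer such that some losing prepared chart has order $<n+1$.

The \emph{point} of a monomial $x^Xy^Yw^i$ is $(Y,i)$, and its \emph{height} is $i$. We call it \emph{good} if $Y+i<n$, or if $Y+i=n$ and $i\notin\Z$. Having a good monomial is invariant under changes of $y,w$ fixing the origin.

\subsection{Behavior under a base step}
Give $x,y$ positive rational weights $\gamma,s$ with $s\notin\Z\gamma$, and put $\rho=[\Z\gamma+\Z s:\Z\gamma]\ge2$. Toric moves in $x,y$ produce the divisor $x'=0$ with these weights. It has a coordinate $U$, a Laurent monomial with $y$-exponent $\rho$. A \emph{base step} passes to a point $U=U_0\neq0$, with parameter $y'=U-U_0$.

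Let $\Phi$ and $\Psi$ be the faces for the weights $(\gamma,0,u)$ and $(\gamma,s,t)$, where $t=u+bs$. Applying Lemma \ref{conc} in both directions gives
\begin{equation}\label{line}
Y+bi\le Y_0+bi_0\qquad\text{for }(Y,i)\in\Psi,\ (Y_0,i_0)\in\Phi,
\end{equation}
with equality only if $(Y_0,i_0)\in\Psi$.

\begin{lem}\label{half}
Suppose that a nonzero coefficient $\psi$ of $w^i$ in $\Psi$ has $Y\le\kappa$. Let $\kappa'$ be its order in $y'$ after the base step and cleaning.
\begin{enumerate}
\item If $i$ or the exponent of $x'$ is not an integer, then $\kappa'\le\kappa/\rho$.
\item Always $\lfloor\kappa'\rfloor\le\lfloor\kappa\rfloor/\rho$ and $\kappa'\le(\kappa+1)/2$.
\item If $\kappa<1$ then $\kappa'\le2/3$. If $\kappa\le2/3$ then $\kappa'\le1/2$.
\end{enumerate}
\end{lem}
\begin{proof}
The $U$-exponents of $\psi$ span an interval of length $\ell\le\kappa/\rho$, which gives (1). The components have length at most $\lfloor\kappa\rfloor/\rho$, which gives the first half of (2).

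Outside case (1), let $q'\ge p$ be the least common denominator of the $U$-exponents. Applying $U\partial_U$ to $\psi^{q'}$ gives $\kappa'\le\ell+1/q'$, which finishes (2). If $\kappa<1$ and $\kappa'>1/2$, then $q'$ is odd and $\ell=(q'-1)/2q'\ge1/3$, so $\kappa'\le2/3$. If also $\kappa\le2/3$, then $\rho=2$ and $\psi$ has a term $x^X$ with $2X\in\Z$. As $p$ is odd, $x^Xw^i$ is an integer monomial, which is impossible in a face.
\end{proof}

After the base step, toric moves in $x',w$ produce the divisor with weights $(\gamma,s,t)$. Its points over $U_0$ in the open torus orbit are the \emph{exits} at depth $t$. They are prepared charts.

\begin{lem}\label{exit}
Every exit has a good monomial in each of the following cases:
\begin{enumerate}
\item $t\notin\Z\gamma$, and $\Psi$ has $Y<n$ and $i\le n$;
\item $\Phi$ has a good point and $1\le b\le2$.
\end{enumerate}
If in {\rm(2)} we have $t\in\Z\gamma+\Z s$, then the exits and the point $w=0$ over $U_0$ have order $<n$.
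\end{lem}
\begin{proof}
Suppose that every nonzero polynomial supported in $\Psi$ has multiplicity $<n$ at an exit. If no cleaning occurs, the order is $<n$. Otherwise take the least power $\Psi^{q'}$ with integer exponents. One of its logarithmic derivatives on the torus is nonzero, and has multiplicity at most $q'n-1$. So $\Psi$ has a fractional monomial of degree $\le n$ at the exit. It therefore suffices to bound multiplicities.

(1) The lattice $L=\{(Y,i)\in\Z^2:sY+ti\in\Z\gamma\}$ contains neither $(1,0)$ nor $(0,1)$. We claim that a polynomial $f$ of bidegree $(d_1,d_2)$, supported in a coset of $L$, has multiplicity $m\le(d_1+d_2)/2$ at any point of $\mathrm{Spec}\,k[L]$. Applied to $q$-th powers, this proves (1).

If a projection $L\to\Z$ is not surjective, the claim follows by considering the leading coefficient in that variable. Otherwise the fiber of $\mathbb G_m^2\to\mathrm{Spec}\,k[L]$ embeds in both factors. Infinitely many graphs of M\"obius maps then contain a given length two subscheme of the fiber. Intersecting $f$ with one of them gives $2m\le d_1+d_2$.

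(2) By \eqref{line} we have $Y\le b(n-i)$, strictly unless $b=1$ and $\Psi$ has a non-integer height. Suppose $t\notin\Z\gamma+\Z s$. A polynomial with top height $i$ then has multiplicity at most $(n-i)+i/2$, and less than $n$ if $i=0$.

Suppose $t\in\Z\gamma+\Z s$. Let $i$ be the largest non-integer height, or the largest height if all are integers. Its coefficient is unchanged by translations of $w$ and has $Y<2(n-i)$. By Lemma \ref{half} its new order is $<n-i$.
\end{proof}

\begin{lem}\label{good}
A prepared chart with a good monomial is winning.
\end{lem}
\begin{proof}
We may assume that the chart is $(x;y,w)$, of order $n$, with a fractional monomial of degree $n$. Blow up the origin.

In the $x$-chart the new face has degree at most $n$. If the degree is $<n$, so is the order at every point. Otherwise its top form contains the good monomial, so every point has a good monomial, and $\mathrm H(\mathrm{ord}_x)$ has grown by $n$. Because of $M$, this happens only finitely often.

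Any other point is, after a linear change, the origin of $(x/y,y,w/y)$. Make toric moves in $x/y,y$. These concern the weights $(1,s,s)$ with $0<s<1$. The outcomes are capped or of order $<n$, by \eqref{line} at corners and by Lemma \ref{exit} with $b=1$ elsewhere.
\end{proof}

\subsection{The starting chart}
Suppose that some losing prepared chart has in $\Phi$ a monomial of non-integer degree $B<n+1$. Then choose one with $B$ minimal. Otherwise choose a losing prepared chart of order $n$ and put $B=n$; in this case $N$ is fractional, by Lemma \ref{good}. After a linear change, $\Phi$ contains $w^B$ for a free variable $w$. The other two variables $x,y$ define the \emph{base}.

\section{The algorithm}

\subsection{Description of the algorithm}
A \emph{base blow up} blows up the curve over the closed point of the base. A base point is \emph{free} if it lies on just one boundary component, and a \emph{corner} otherwise. The devil always picks a losing outcome.

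We will construct free base points $\mathcal O_j=k\{x_j,y_j\}$, joined by base steps with weights $(\gamma_j,s_j)$ and index $\rho_j=\gamma_j/\gamma_{j+1}$. Put $\Gamma_j=\Z\gamma_j$ and $\mu_j=\gamma_j\,\mathrm{ord}_{x_j}$. The number $\Lambda=\mu_j(M)$ is constant.

For $a$ in the maximal ideal $\mathfrak m_j$ of $\mathcal O_j$, give $(x_j,y_j,w-a)$ the weights $(\gamma_j,0,t)$. Denote the value of $\mathrm H$ by $D_j(a,t)$ and the face by $\Phi_j(a,t)$. We call $t$ the \emph{depth}. The extreme heights of the face are the two slopes of $D_j(a,\cdot)$. For $t\in\Gamma_j$, let $P_j(a,t)$ be the prepared chart $(x_j;y_j,(w-a)/x_j^{t/\gamma_j})$. Its \emph{centers} are the elements of $a+x_j^{t/\gamma_j}\mathfrak m_j$.

Call a depth \emph{mild} for $a$ if it is capped or its face has a point with $Y\le1/2$. By \eqref{line} with $b=0$ and Lemma \ref{half}, a mild depth stays mild at later stages. For the same reason,
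\begin{equation}\label{fixed}
\text{for fixed $a$ and large $j$, all depths are mild.}
\end{equation}

\begin{lem}[Descent]\label{desc}
Let $P_j(a,t)$ be losing. Suppose that all depths in $[t,t+\gamma_j]$ are mild and that all heights at positive depth are $\le B$. Then $P_j(a+cx_j^{t/\gamma_j+1},t+\gamma_j)$ is losing for some $c\in k$, and $t+\gamma_j\le2\Lambda$.
\end{lem}
\begin{proof}
Blow up the $y_j$-axis. The outcomes are the stated charts and one corner. Toric moves at the corner give capped charts, charts of order $\le1/2$, and torus points at depths outside $\Gamma_j$.

At such a torus point consider the coefficient of $y_j^Y$, where $Y\le1/2$. If $Y=0$, Lemma \ref{half}(2) in the variable $w$ gives order $<n$. If $Y>0$, we obtain a fractional monomial of degree at most $(1+B)/2$. It is good, or its degree lies strictly between $n$ and $B$. So the corner is winning.

The new losing chart has a point with $Y\le1/2$, and so of height $\ge1/2$. Hence $D_j(a,\cdot)$ has slope $\ge1/2$ up to this depth, which gives the bound.
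\end{proof}

\noindent\fbox{\textbf{Algorithm}}\quad First make base blow ups until a free point $\mathcal O_0$ is reached.

\smallskip
\noindent Step 1. Apply Lemma \ref{desc} as long as some center allows it. Each time use a center lying in $\mathcal O_l$ with $l$ least. Call the last position $P_j=P_j(a_j,t_j)$.

\noindent Step 2. Make base blow ups until a corner, and after it a free point, has been met. After subtracting a polynomial in $x_j$ from $y_j$, this is a base step. Return to Step 1 with $P_{j+1}(a_j,t_j)$.
\smallskip

The hypothesis on heights holds throughout. Indeed, the face at depth $0$ is the cleaned transform of $N\Phi(0,w)$. This contains height $B$ if $B\notin\Z$.

If $B=n$, it contains height $n$ up to and including the first stage at which the $x_j$-exponent of $N$ is an integer. At that stage the coefficient of $w^n$ has order in $(0,1/2]$, at every depth where it occurs. The current position is mild, so it has a point other than $(0,n)$ with $Y\le1/2$ and $i\le n$. Such a point is good or has non-integer degree $<n+1$. This contradicts the choice of the starting chart, so that stage never comes.

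\begin{lem}\label{finite}
The base blow ups at the start and in Step 2 end after finitely many moves.
\end{lem}
\begin{proof}
Suppose that only free points occur. Eventually $h$ is independent of $y$ modulo $xM^d$. Then all depths are mild for all $a\in k[x]$, and Lemma \ref{desc} applies forever. This contradicts its bound.

Suppose that only corners occur from some time on. They define a total order on the exponents $\alpha$ of base monomials $\mathbf x^\alpha$. Fix a center $a$. At a late corner the faces for $w-a$ form a single Newton polygon. Each edge is a monomial times a fractional polynomial in some $(w-a)/\mathbf x^\alpha$, with $\alpha\in\Q^2$.

Make toric moves in all three variables. A vertex gives order $\le1/2$. Suppose that an edge, after translation to a nonzero value and cleaning, has order $e<n$. Then every chart above that value has order $<n$: further cleaning changes $e$ only if $e\in\Z$, and then adds at most $1/2$. Since the position is losing, some edge has a value $c$ with $e\ge n$. This forces $\alpha\in\Z^2$, by Lemma \ref{half}(2).

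Without making these moves, replace $a$ by $a+c\mathbf x^\alpha$ and repeat. Then $\alpha$ increases and $e$ does not, so $e$ becomes constant from some $\alpha_0$ on. The later edges are the cleaned forms of $N'(w-a-c\mathbf x^\alpha)^e$, for a fixed monomial $N'$. Fix a corner at which $\mathrm H(\lambda,\lambda(\alpha_0))$ is linear in $\lambda$. Lemma \ref{conc}, applied to the term of height $e-n$, shows inductively that $\alpha\in\alpha_0+\mathbb N^2$ there. Also $N'\mathbf x^{e\alpha}$ precedes $M$ in the order. If the order is archimedean, only finitely many $\alpha$ are possible, a contradiction.

Otherwise we may take the order to be lexicographic. The first coordinate $\alpha_1$ is bounded, so it becomes constant, and the remaining translations sum to $x^{\alpha_1}c(y)$ with $c\in k[[y]]$. The weight $(1,0,\alpha_1)$ is not capped, since otherwise the second coordinate would be bounded too. The components of its face vanish along this sum, so $c\in k\{y\}$. Add the whole sum to $a$ and continue. Then $e$ drops or $\alpha_1$ increases. This can happen only finitely often, a contradiction.
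\end{proof}

\subsection{The limit}
By Lemma \ref{half}(1), every nonzero element of $\mathcal O_\infty=\bigcup\mathcal O_j$ is eventually a power of $x_j$ times a unit. So $\mathcal O_\infty$ is a henselian valuation ring, with valuation $\nu=\lim\mu_j$. Extend $\nu$ to an algebraic closure of its fraction field $K$. The $t_j$ increase to some $t_\infty\le2\Lambda$. A \emph{limit point} is an $\omega\in\overline K$ with $\nu(\omega-a_j)>t_j$ for all $j$.

\begin{lem}\label{norat}
No limit point lies in $\mathcal O_\infty$. In particular $t_j<t_\infty$.
\end{lem}
\begin{proof}
Let $a\in\mathcal O_l$ be a limit point. Suppose that $\mu_{j+1}(a-a_j)<t_j$ for all large $j$. Then $a-a_j$ and $a-a_{j+1}$ have the same initial form for $\mu_{j+1}$. Its order is halved at each stage and reaches $0$. This gives $\nu(a-a_j)<t_j$, which is false. So $a$ is a center of the current position at the start of arbitrarily late stages.

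Let $J=\{f\in\mathcal O_l:\nu(f)>t_j\text{ for all }j\}$. The set $\nu(\mathcal O_l)$ is discrete and $J$ is finitely generated. So for large $j$, every $f\in\mathcal O_l$ with $\nu(f)>t_{j-1}$ lies in $J$ and has $\mu_j(f)>t_j$.

By \eqref{fixed}, the center $a$ allows a descent. Hence Step 1 uses a center in $\mathcal O_l$, and therefore in $a+J$. Since $a$ is a limit point, it is again a center of the new position. Thus Step 1 never stops, a contradiction.
\end{proof}

\section{Analysis of the non-integer heights}

\noindent\fbox{\textbf{Situation}}\quad For $t\le t_l$, the value $D_j(a_l,t)$ increases with $j$ to a limit independent of $l$. This limit is concave with slopes in $\frac1q\Z\cap[0,B]$, so it equals $c_0+\chi t$ on an interval ending at $t_\infty$.

Fix a rational $t_*$ inside this interval; we will increase it finitely often. Replace $w$ by $w-a_l$, where $t_l>t_*$. \emph{From now on $j$ is large, elements $a\in\mathcal O_j$ satisfy $\mu_j(a)>t_*$, and depths are rational and $\ge t_*$.}

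Since slopes are discrete, $\Phi_j(a,t_*)$ has the single height $\chi$. By Lemma \ref{half} its coefficient has order $\le1/2$, and order $0$ if $\chi\notin\Z$. Hence all heights are $\le\chi$, and $D_j(a,t)\le c_0+\chi t$. In particular no depth below $t_\infty$ is capped.

Suppose that a limit point $\omega$ exists. As $K$ is henselian, all roots of its minimal polynomial $Q$ are limit points. So Section 2 applies to $Q$ over $\mathcal O_j$, with a monomial of value $\ge t_\infty$. Let $\tau_j(a)$ be the $\mu_j$-value of $Q(a)^{1/\deg Q}$, and let $\beta_j(a)$ be the order in $y_j$ of its initial form.

By Lemma \ref{norat}, $\tau_j=\max_a\tau_j(a)$ is less than $t_\infty$, and it tends to $t_\infty$. By \eqref{line} and Lemma \ref{half}, the face of $Q$ eventually has order $\le1/2$. Hence
\begin{equation}\label{hull}
\tau_{j+1}\le\tau_j+\tfrac12s_j,\qquad
\beta_{j+1}(a)\le\tfrac12\beta_j(a),\qquad
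\beta_j(a)\le\tfrac12\ \text{ if }\tau_j(a)=\tau_j.
\end{equation}
By Lemma \ref{conc}, choose $e_j\in\mathcal O_j$ with $\tau_j(e_j)=\tau_j$ and $\tau_{j+1}(e_j)=\tau_{j+1}$. If there is no limit point, put $\tau_j(a)=\infty$.

\begin{prop}\label{frac}
Suppose that the part $\Phi^*$ of $\Phi_j(a,t)$ with non-integer heights is nonzero. Put $\tau=\tau_j(a)$.
\begin{enumerate}
\item If $\tau\ge t$, the top coefficient of $\Phi^*$ has order $0$.
\item Let $\chi>n$. Then a limit point exists. If $\tau>t$, the only height of $\Phi^*$ is $\chi$. If $\tau=t$, its top height is $\chi$ and its lowest is $\le1/2$. If $\tau<t$, all its heights are $\le1/2$.
\item If $\tau\le t\le2t_\infty-t_*$ and $\beta_j(a)\le1/2$, then $\Phi^*$ has a good point with $Y\le(\chi-i)/2$.
\item If $\tau<t\in\Gamma_j$ and $\Phi^*$ has a point with $Y\le1/2$, then it has a good point.
\end{enumerate}
\end{prop}

\begin{proof}
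\textbf{Step 1. Cleaning over $\overline K$.}
Replace the coefficients of $h$ by high truncations, so that $h$ is a polynomial in $w$. This changes nothing below the value $\Lambda$. Let $\mu$ be the valuation $\mu_{j,\varepsilon}$ with weights $(\gamma_j,\varepsilon)$, for a small rational $\varepsilon\ge0$, extended to $\overline K$. Let $\mu_{a,t}$ give $w-a$ the weight $t$, and put
\[
G_\mu(a,t)=\sup\big\{\min(\mu_{a,t}(h(r))/d,\ \Lambda):r\in\overline K[w],\ \deg r\le d'\big\},
\]
where $d'\ge\Lambda/t_*$ is fixed. Clearly $G_{\mu_j}\ge D_j$.

Over $\overline K$ we can remove all integer heights from the face, and no others. So for small $\varepsilon\ge0$ and $|\varepsilon'|$,
\begin{equation}\label{pert}
G_{\mu_{j,\varepsilon}}(a,t+\varepsilon')=D_j(a,t)+\min_{\Phi^*}(\varepsilon Y+\varepsilon'i).
\end{equation}
The proof of Lemma \ref{conc}, with expansions in $w-a$ over $\overline K$, also gives
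\begin{equation}\label{tang}
G_{\mu_j}(a,t')\le D_j(a,t)+i(t'-t)\quad\text{for each height $i$ of $\Phi^*$.}
\end{equation}

\textbf{Step 2. A formula independent of $j$.}
The two-sorted theory of nontrivially valued algebraically closed fields eliminates quantifiers \cite[Theorem 2.1.1]{HHM}. So $G_\mu(a,t)$ is a semilinear function, independent of $\mu$, of $t$ and the values $\mu(Q_l(a))$ of finitely many $Q_l\in K[w]$. Here semilinear means affine on each piece of a finite partition defined by linear inequalities.

Increase $t_*$ so that the roots of the $Q_l$ other than limit points have value $<t_*$. For large $j$, the valuations $\mu$ and $\nu$ agree on any given finite subset of $K$. By quantifier elimination again, we can number the roots of $Q$ and the $Q_l$ so that they and their differences have the same values for $\mu$ as for $\nu$. It follows that
\[
G_\mu(a,t)=\varphi\big(\min(t,\mu(a-\omega)),\,t\big)
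\]
for one semilinear $\varphi$, whenever $t_*<\mu(a-\omega)<t_\infty$. The minimum appears because $G$ depends only on the disc. We have $\mu_{j,\varepsilon}(a-\omega)=\tau+\varepsilon\beta$, where $\beta=\beta_j(a)$. Without a limit point, $G$ depends on $t$ only. Taking $a=a_l$ and letting $j\to\infty$ gives $\varphi(t,t)\ge c_0+\chi t$ for $t<t_\infty$, with equality if $\chi\notin\Z$.

\textbf{Step 3. Proof of (1), (2) and (4).}
If $\tau\ge t$ and $\varepsilon'<0$, then \eqref{pert} is independent of $\varepsilon$. This proves (1).

Let $\chi>n$, and let $\delta\le1/2$ be the power of $p$ such that $\chi/\delta$ is an integer prime to $p$. Let $\sigma\in(t_*,t_\infty)\cap\bigcup\Gamma_l$. For suitable $l$ and late stages, the face at $(a_l,\sigma)$ has the single height $\chi$. After adding a monomial of value $\sigma$ to $a_l$, it contains the height $\delta$. So $G$ depends on $a$, and a limit point exists. Moreover \eqref{tang} gives
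\[
\varphi(\sigma,t')\le c_0+\chi\sigma+\delta(t'-\sigma)\qquad(t'\ge\sigma).
\]
These $\sigma$ are dense and $\varphi$ is semilinear. So after increasing $t_*$ the inequality holds for all $\sigma\in(t_*,t_\infty)$. With $\varphi(\tau,\tau)=c_0+\chi\tau$, \eqref{pert} and \eqref{tang}, it proves (2), with $\delta$ in place of $1/2$.

In (4), a general translation by $cx_j^{t/\gamma_j}$ creates a point with $Y\le1/2$ and non-integer height $\le1/2$. It changes neither $\tau$ nor $\beta$. By \eqref{pert}, it therefore does not change $\min_{\Phi^*}(Y+i)$. So this minimum is $\le1\le n$.

\textbf{Step 4. Proof of (3).}
Increase $t_*$ so that the following holds. If an affine piece $\ell$ of $\varphi$ satisfies $\ell(\sigma,t')\le c_0+\chi t'$ somewhere in $[t_*,2t_\infty-t_*]^2$, then $\ell(t_\infty,t_\infty)\le c_0+\chi t_\infty$.

Let $i$ be the lowest height of $\Phi^*$ and $Y$ the order of its coefficient. If $\beta=0$, then $Y=0$ by \eqref{pert}. Otherwise \eqref{pert}, with $0<\varepsilon\ll\varepsilon'$, exhibits the affine piece
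\[
\ell(\sigma,t')=D_j(a,t)+(Y/\beta)(\sigma-\tau)+i(t'-t).
\]
It has $\ell(t_\infty,t_\infty)\le c_0+\chi t_\infty$. By \eqref{tang}, $\ell(\tau,\tau)\ge\varphi(\tau,\tau)\ge c_0+\chi\tau$. Hence $Y/\beta+i\le\chi$.

In both cases $Y\le(\chi-i)/2$, so $Y+i\le(\chi+i)/2$. This is $<n$ if $\chi\le n$. If $\chi>n$, it is at most $(\chi+\delta)/2\le(n+1)/2\le n$.
\end{proof}

\begin{lem}\label{exit2}
For the base step at stage $j$, Lemma {\rm\ref{exit}(1)} holds without the hypothesis $i\le n$.
\end{lem}
\begin{proof}
By Proposition \ref{frac} we may assume that the top height is $\chi>n$ and $\tau_{j+1}(a)\ge t$. The top coefficient $A$ has $Y=0$, by \eqref{line} with $u=t_*$. If $t\notin\Gamma_{j+1}$, apply Lemma \ref{half}(2) in the variable $w$. If $t=\tau_{j+1}\in\Gamma_{j+1}$, apply Proposition \ref{frac}(3) at each exit.

Otherwise the non-integer part of the face is that of $A(w-a-c)^\chi$, with $c$ integer. Its coefficients show that $c$ is a Laurent polynomial. Since $Ac^n$ has $0\le Y<n$, the element $c$ is a multiple of a power of $x_j$. As $t\notin\Gamma_j$, we get $c=0$. Every exit then has the point $(0,\delta)$.
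\end{proof}

\section{Analysis of the jumps and eventual decrease}

\subsection{Where the height falls below $n$}
The faces of $P_j$ and of $P_{j+1}(a_j,t_j)$ have a point with $Y\le1/2$ and no good point. By Proposition \ref{frac}(1),(4), both have a height $\ge n$. In particular $\chi\ge n$.

Let $u_j(a)$ be the least depth that is capped or whose face has a height $<n$. Then $u_j(a_j)\ge t_j$ and $u_{j+1}(a_j)\ge t_j$. If a face has all its heights in $[n,n+1)$, its components vanish only at $w=a$. Hence
\begin{equation}\label{uniq}
\mu_j(a-a')<u_j(a)\ \Longrightarrow\ u_j(a')=\mu_j(a-a').
\end{equation}

\begin{lem}\label{apex}
If $\Phi_j(a,t)$ has a height $\ge n$, its top coefficient has order $\le1/2$. If a limit point exists, the convex hull of $\Phi_j(e_j,\min(\tau_j,u_j(e_j)))$ contains a point $(\kappa_j,n)$ with $\kappa_j\le2/3$.
\end{lem}
\begin{proof}
If $\chi=n$, the coefficient in question is the one at depth $t_*$. So let $\chi>n$, and take $\kappa_j$ least possible. We compute the displayed face at stage $j+1$ with the center $e_j$. It satisfies $Y+bi\le\kappa_j+bn$, and there are three cases.
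\begin{itemize}
\item The top height is $n$. Then its coefficient has $Y\le\kappa_j$, and Lemma \ref{half} applies.
\item The top height is $\chi$ and the depth is $\tau_{j+1}$. Then $\kappa_{j+1}\le1/2$, by Proposition \ref{frac}(1),(3).
\item The top height is $\chi$ and there is an integer height $i<n$. Then $b(\chi-n)\le\kappa_j$, so $Y\le\kappa_j(\chi-i)/(\chi-n)$ at height $i$. Lemma \ref{half}(2) and interpolation with $(0,\chi)$ give $\kappa_{j+1}<\kappa_j/2+1/4$.
\end{itemize}
Hence eventually $\kappa_j\le2/3$, and in the first case the top coefficient has order $\le1/2$.

It remains to consider an arbitrary face of top height $n$. By Proposition \ref{frac}(2), the top height is already $n$ at depth $\min(t,\tau_j(a))$. The disc of that depth contains $e_j$, so the coefficient is the one just bounded.
\end{proof}

\begin{prop}\label{core}
Put $u=u_j(a)$.
\begin{enumerate}
\item We have $u<t_j+\gamma_j$, and $u$ is not capped. If $u>t_j$, then $a$ is a center of $P_j$.
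\item If $\nu(a-a_j)>\min(u,t_j)$, then $\Phi_j(a,u)$ has no good point.
\item If $\Phi_j(a,t)$ has a height $\ge n$, then $\Phi_j(a',t)$ has no good point for some $a'$ with $\mu_j(a'-a)\ge t$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $u>t_j$. By \eqref{uniq}, $\mu_j(a-a_j)\ge t_j$. The face $\Phi_j(a,t_j)$ has heights in $[n,n+1)$. By Lemma \ref{apex} and Proposition \ref{frac}(1), it has order $<1$ at each nonzero point. Since $P_j$ is losing, $a$ is a center of it. Since Step 1 has stopped, some depth $\le t_j+\gamma_j$ is not mild. By Lemma \ref{apex} all heights there are $<n$.

(2) If $u\le t_j$, the face is obtained from $\Phi_j(a_j,u)$ by a translation vanishing at $y_j=0$. So it has no good point.

Let $u>t_j$, and suppose that there is a good point. Descend from the losing position $P_{j+1}(a,t_j)$ by blowing up the $y_{j+1}$-axis repeatedly, and write depths as $t=u+bs_j$. By \eqref{line}, the face $\Psi$ has $Y<n$ for $0\le b<1$, and $Y<2(n-i)$ for $1<b\le2$. For $b<0$ it has $Y\le1/2$, by Lemma \ref{apex} at the same depth. So toric moves win at each corner with $b\le2$, by Lemmas \ref{half}, \ref{exit} and \ref{exit2}.

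If the devil leaves the center $a$ at a depth with $b<1$, then $t\in\Gamma_j$ by Lemma \ref{exit2}, and so $t>u$. We follow him by adding to $a$ a monomial in $x_j$, which does not change $\Phi_j(a,u)$. The first $t\in\Gamma_{j+1}$ with $b\ge1$ has $b<2$. There all outcomes are winning by Lemma \ref{exit}, a contradiction.

(3) If $t\le t_j$, take $a'=a_j$, using \eqref{uniq}. Otherwise take $a'=a$, using (1) and (2).
\end{proof}

\subsection{Two estimates}
\begin{lem}\label{num}
In \eqref{line}, suppose that the convex hull of $\Phi$ contains $(\kappa,n)$ with $\kappa<1$, that $i_0\le n-1$, and that $\Psi$ has a height $\ge n$. Let $m\ge1$. Then the points of $\Psi$ with $i\le n-1$ satisfy:
\begin{enumerate}
\item if $Y_0<m(n-i_0)$, then $Y<1+m(n-i)$, and $Y<mn$ when $i=0$;
\item if $Y_0<1+(n-i_0)$, then $Y<2(n-i)$.
\end{enumerate}
\end{lem}
\begin{proof}
If $b\le0$, then $Y\le\kappa$. Let $b>0$, and put $\kappa'=\min(\kappa,\,Y_0-b(n-i_0))$. The point of height $\ge n$ shows that $\kappa'\ge0$, and we have $Y\le\kappa'+b(n-i)$. In (1) we get $b<m$ and $Y_0+bi_0<mn$. In (2) we get $\kappa'+b<2$.
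\end{proof}

Say that $(a,t)$ has property $C(m)$ at stage $j$ if every face $\Phi_j(a',t)$ with $\mu_j(a'-a)\ge t$ has a point with $i<n$ and $Y<m(n-i)$. Define $C'$ in the same way, with the inequality $Y<1+(n-i)$. By Proposition \ref{core}(3), no face with a height $\ge n$ has $C(1)$.

\begin{lem}\label{cross}
Let $\Psi$ be a face for $(\gamma_j,s_j,t)$ with integer heights and top height $n$, and with $Y<1$ at height $n$. Assume that it is not \emph{solvable}, that is, no translation by an element of $k[x_j^{\pm1},y_j]$ of weight $t$ removes all lower heights. Then at stage $j+1$:
\begin{enumerate}
\item if $m\in\Z_{>0}$ and $Y<\rho_jm(n-i)$ for $i<n$, then $C(m)$ holds;
\item if $\rho_j=2$, $Y<1+2(n-i)$, and $Y<2n$ at height $0$, then $C'$ holds.
\end{enumerate}
\end{lem}
\begin{proof}
If $t\notin\Gamma_{j+1}$, this is Lemma \ref{half}(2). Otherwise the $y_j$-exponents of the integer monomials of weight $t$ fill a residue class modulo $\rho_j$.

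(1) Suppose that a translation violates $C(m)$. Only its class modulo $y_{j+1}^m$ matters. So we may take it to be a combination of the $m$ monomials with $0\le Y<\rho_jm$. Such a translation preserves the hypothesis. The components at height $i<n$ then have length $<m(n-i)$ in $U$, and vanish to order $m(n-i)$. So they are zero, and $\Psi$ is solvable.

(2) Suppose that a translation $c$ violates $C'$. Only $c$ modulo $y_{j+1}^2$ matters. If the residue class is even, take $c$ with $Y\in\{0,2\}$. The components at height $i<n$ have length $\le n-i$ and vanish to order $>n-i$. So $\Psi$ is solvable.

If the class is odd, first translate by the monomial with $Y=1$ that agrees with $c$ at $U_0$. This preserves the hypothesis. The components at height $0$ now have length $<n$ and vanish to order $n$, so they are zero. The top coefficient has order $<1$, so the rest of $c$ must have order $\ge2$. It can be dropped, and we conclude as before.
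\end{proof}

\subsection{Eventual decrease}
\begin{proof}[Proof of Theorem \ref{mon}]
We derive a contradiction in each of three cases.

\smallskip
\noindent\underline{Case 1: there is no limit point.}

Here $\chi=n$. By Propositions \ref{frac}(1) and \ref{core}(3), every face containing the height $n$ has only integer heights.

At a given stage, some $(a,u)$ with $u=u_j(a)$ has $C(m)$ for some $m$. This is clear if some $u_j(a)$ exceeds $t_j$, since it is then not in $\Gamma_j$. Otherwise take $(a_j,t_j)$. If every $C(m)$ failed, the face would be $A(w-a_j-c)^n$ with $c$ a power series, necessarily algebraic. Then $u_j(a_j+c)>t_j$, contrary to assumption.

Suppose that $(a,u)$ has $C(m)$ with $m\ge2$. By \eqref{uniq} we have $u\ge t_j$, and we may take $a$ to be a center of $P_j$. Starting from $a'=a$, consider the face $\Psi$ at depth $u'=u_{j+1}(a')\ge t_j$. As long as it is solvable, translate $a'$ accordingly. Each translation increases $u'$ from a value in $\Gamma_{j+1}$, so the process ends.

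We claim that throughout $a'\in\mathcal O_j$, that $t=\min(u,\mu_j(a'-a))$ exceeds $t_*$, and that $\Phi_j(a',t)$ satisfies the hypothesis of Lemma \ref{num}(1). While $t=u$ this is $C(m)$.

Write $u'=t+bs_j$, and consider a monomial $x_j^Xy_j^e$ of a translation made while $t=u$. The constant coefficient of $\Psi$ shows that $e<m$ and $ne\le1/2+bn$. If $e=0$, its $\mu_j$-value is $u'$. If $e\ge1$, then $b\ge1/2$, and its $\mu_j$-value is at least $t-s_j/2\ge2t-u'$. In both cases this value tends to $t_\infty$, by Proposition \ref{core}(1).

If $t$ drops below $u$, the initial form of $a'-a$ is such a monomial, and afterwards $t+es_j<u'$. The face $\Phi_j(a',t)$ then contains $(\kappa,n)$ and $(\kappa+en,0)$, with $\kappa\le1/2$ and $e<m$. By \eqref{line}, all later translations have $y_j$-degree $\le e$, and so $\mu_j$-value $>t$. They do not change this face. The claim follows.

Lemmas \ref{num} and \ref{cross} now give $C(\lfloor m/\rho_j\rfloor+1)$ at stage $j+1$. So $m$ decreases, unless $m=\rho_j=2$, in which case we obtain $C'$. Starting from $C'$, run the process once more with $m=2$. The reference face satisfies the hypothesis of Lemma \ref{num}(2), since $e\le1$. Then Lemma \ref{cross}(1) gives $C(1)$. Thus $C(1)$ is always reached, a contradiction.

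\smallskip
\noindent\underline{Case 2: there is a limit point, and $u_j(e_j)<\tau_j$ for all large $j$.}

Since $\nu(e_j-\omega)\ge\tau_j$, Proposition \ref{core}(2) shows that $\Phi_j(e_j,u_j(e_j))$ has no good point. By Proposition \ref{frac}, its heights below $n$ are integers. The next such face can be computed with the same center $e_j$.

Apply Lemmas \ref{apex}, \ref{num} and \ref{half}(2). A point with $Y<m(n-i)$ is followed by one with $i<n$ and $\lfloor Y\rfloor\le m(n-i)/2$. So the integer $m$ decreases to $2$, and next we get a point with $Y<1+(n-i)$. Lemma \ref{num}(2) then gives a good point, a contradiction.

\smallskip
\noindent\underline{Case 3: there is a limit point, and $u_j(e_j)\ge\tau_j$ for some large $j$.}

Put $v_j=\max_au_j(a)$. By Proposition \ref{core}(1) and \eqref{uniq}, the maximum exists and tends to $t_\infty$. By \eqref{uniq} and \eqref{hull},
\[
(\dagger_j)\qquad v_j\ge\tau_j,\quad\text{and }\ \beta_j(a)\le\tfrac12\ \text{ whenever }u_j(a)=v_j.
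\]
We show that $(\dagger_j)$ implies $(\dagger_{j+1})$ and $v_{j+1}>v_j+s_j/2$.

By Propositions \ref{frac}(3) and \ref{core}(3), the face at depth $v_j$ has integer heights. It contains $(\kappa,n)$ with $\kappa\le1/2$. Take a center $a$ of $P_j$ with $u_j(a)=v_j$. Add to it a polynomial in $x_j$ of value $>t_j$, so that $u'=u_{j+1}(a)$ is maximal. Such additions change neither that face nor $\beta_j(a)$.

Suppose that $u'<v_j+s_j/2$. Then $\Psi$ at depth $u'$ has $Y<n$, and $Y<2(n-i)$ at integer heights $i<n$. So any height $<n$ gives a good point at stage $j+1$. For an integer height this is Lemma \ref{half}, and otherwise it is Proposition \ref{frac} with \eqref{hull}. In particular $u'\ne t_j$, because $P_{j+1}(a,t_j)$ is losing.

If $u'\in\Gamma_{j+1}$, the exits at this depth also have good points. For $u'\in\Gamma_j$ this follows from the same argument and the maximality of $u'$. Otherwise it is Lemma \ref{exit2}. In all cases Proposition \ref{core}(3) is contradicted.

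Hence $u'\ge v_j+s_j/2\ge\tau_{j+1}$, and $(\dagger_{j+1})$ follows from \eqref{uniq} and \eqref{hull}. Suppose that $v_{j+1}=v_j+s_j/2$. Then $\Psi$ has integer heights, is not solvable, and has $Y<2(n-i)$ for $i<n$. Lemma \ref{cross} gives $C(1)$, which is impossible.

By \eqref{hull}, the sequence $v_j-\tau_j$ is now nonnegative and strictly increasing. But it tends to $0$. This contradiction completes the proof.
\end{proof}

\section{From the monomial case to principalization}

We use embedded resolution of surfaces with boundary \cite[Theorem 0.3 of the arXiv version]{CJS} in the following form. On a regular excellent threefold with a simple normal crossing boundary, blow ups with regular centers having normal crossings with the boundary turn any divisor, together with the boundary, into a simple normal crossing divisor.

\begin{proof}[Proof of Theorem \ref{main}]
(1) It suffices to turn the product $f$ of a set of nonzero generators of $\mathcal I$ into a monomial, since toric moves then principalize $\mathcal I$. After toric moves for the Newton polyhedron of $f$, we have $f=(\text{boundary monomial})\cdot f_1$, where $f_1$ does not vanish identically on the smallest boundary stratum.

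Choose coordinates $(u_1,u_2,u_3,z)$ with $z$ free, such that $f_1(0,z)$ has finite order $d$. We use induction on $d$, the cases $d\le1$ being clear. We may replace $f_1$ by a reduced Weierstrass polynomial $h$.

If $h$ has only one root, then $h=z^d-g$, where $d$ is a power of $p$ and $\partial g/\partial u_i\ne0$ for some $i$. Replace the coordinate $u_i$ by $u_i(1+z)$. This preserves $d$ and the boundary, and makes $\partial h/\partial z$ nonzero modulo $h$. So we may assume that $h$ has two distinct roots.

Let $\delta_l$ be the $l$-th elementary symmetric function of the differences of the roots. By \cite{CJS} and toric moves on $k\{u\}$, we force a boundary monomial $M$ such that all $\delta_l/M^l$ are integral and one is a unit. We are now in the Setting. Apply Theorem \ref{mon}, blowing up the products of its centers with the $z$-axis. Then replace $z$ by $z-r$, where $r$ is optimal for each boundary variable and cleans the face.

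\emph{Order $<1$.} Put $Z=z/N$. Then $h/N^d$ equals $(Z-\Phi(v))^d$ modulo positive powers of the boundary variables. Make toric moves in $x,z$ until $Z$ or $Z^{-1}$ has nonnegative exponents. If $Z=\infty$ at the outcome, $h$ is a monomial times a unit. If $Z=0$, the remaining factor restricts on the stratum to $\Phi^d$, of order $<d$. If $Z$ is a unit, that factor is a unit unless $\Phi(0)\neq0$. In that case $N$ is fractional, so $Z=V^{1/\rho}$ for a torus coordinate $V$ and some $\rho\ge2$. The order is then at most $d/\rho$.

\emph{Capped chart.} At the origin, $M^{-d}h(MZ)$ reduces to a monic polynomial in $Z$ with two distinct roots. This persists under further blow ups of $k\{u\}$. By \cite{CJS}, make the nonzero coefficients of $h$ monomials times units. By toric moves, make the shape of the Newton polygon of $h$ independent of the positive boundary weights.

Now make toric moves for the Newton polyhedron of $h$. At each outcome, the order of the remaining factor on the stratum is at most the multiplicity of a nonzero root of an edge polynomial. This is $<d$, because of the two distinct roots.

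In both cases $d$ drops, which proves (1).

(2) Call a closed point settled if it has an \'etale neighborhood admitting a tower. A point at which the goal holds is settled. A center in the game is defined on an \'etale neighborhood. Suppose that all closed points above the given point in its blow up are settled. By properness and quasi-compactness, finitely many of their neighborhoods cover the preimage of a smaller neighborhood. So the given point is settled.

An unsettled point would therefore let the devil play forever, contradicting (1). Finitely many settled neighborhoods cover $W$, and we take the disjoint union of their towers.
\end{proof}

\section{Comparison with dimension 3}

In \cite{KM2} the base of our fibration is a curve, and one halving offsets each jump. In dimension 4 the base is a surface. The halving now acts on the end of the Newton polygon, and Proposition \ref{frac} prevents hidden terms of non-integer height from undoing it.

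We fall short of the full resolution problem in three respects.
\begin{enumerate}
\item The centers of \cite{KM2} lie in the singular locus of the idealistic filtration. Ours need not, so we do not prove order reduction by permissible centers.
\item The strategies at different points are not shown to be compatible. So we do not remove the \'etale covers from Theorem \ref{main}(2).
\item Section 4 uses that the successive point blow ups of a surface exhaust a valuation ring. This fails for threefolds, and we prove nothing in ambient dimension 5 or more.
\end{enumerate}

\begin{thebibliography}{HHM}
\bibitem[BV]{BV} A. Benito, O. Villamayor, Techniques for the study of singularities with applications to resolution of 2-dimensional schemes, Math. Ann. 353 (2012).
\bibitem[CJS]{CJS} V. Cossart, U. Jannsen, S. Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270 (2020); arXiv:0905.2191.
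\bibitem[CM]{CM} S. D. Cutkosky, H. Mourtada, Defect and local uniformization, arXiv:1711.02726.
\bibitem[CP1]{CP1} V. Cossart, O. Piltant, Resolution of singularities of threefolds in positive characteristic I, II, J. Algebra 320 (2008), 321 (2009).
\bibitem[CP2]{CP2} V. Cossart, O. Piltant, Resolution of singularities of arithmetical threefolds, J. Algebra 529 (2019).
\bibitem[CRS]{CRS} F. Cano, C. Roche, M. Spivakovsky, Reduction of singularities of three-dimensional line foliations, arXiv:1009.1348.
\bibitem[DP]{DP} C. De Concini, C. Procesi, Complete symmetric varieties II, Adv. Stud. Pure Math. 6 (1985).
\bibitem[Ha]{Ha} H. Hauser, On the problem of resolution of singularities in positive characteristic, Bull. Amer. Math. Soc. 47 (2010).
\bibitem[HHM]{HHM} D. Haskell, E. Hrushovski, D. Macpherson, Definable sets in algebraically closed valued fields: elimination of imaginaries, J. Reine Angew. Math. 597 (2006).
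\bibitem[Hi]{Hi} H. Hironaka, Characteristic polyhedra of singularities, J. Math. Kyoto Univ. 7 (1967).
\bibitem[HL]{HL} E. Hrushovski, F. Loeser, \emph{Non-archimedean tame topology and stably dominated types}, Ann. of Math. Stud. 192 (2016).
\bibitem[HP]{HP} H. Hauser, S. Perlega, Cycles of singularities appearing in the resolution problem in positive characteristic, J. Algebraic Geom. 28 (2019).
\bibitem[Hu]{Hu} Y. Hu, Introduction to universal equations and characteristic-free resolution, arXiv:2608.10272.
\bibitem[Ka]{Ka} I. Kaplansky, Maximal fields with valuations, Duke Math. J. 9 (1942).
\bibitem[KM1]{KM1} H. Kawanoue, K. Matsuki, Resolution of singularities of an idealistic filtration in dimension 3 after Benito--Villamayor, Adv. Stud. Pure Math. 70 (2016).
\bibitem[KM2]{KM2} H. Kawanoue, K. Matsuki, A new strategy for resolution of singularities in the monomial case in positive characteristic, Rev. Mat. Iberoam. 34 (2018); arXiv:1507.05195.
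\bibitem[Moh]{Moh} T. T. Moh, On a stability theorem for local uniformization in characteristic $p$, Publ. RIMS 23 (1987).
\bibitem[PS]{PS} A. Perry, S. Schreieder, Resolution of singularities in large characteristic, in arXiv:2612.50916.
\bibitem[T]{T} C. Tian, Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent, arXiv:2608.20066.
\bibitem[Z]{Z} O. Zariski, Local uniformization on algebraic varieties, Ann. of Math. 41 (1940).
\end{thebibliography}

\end{document}
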